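\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\M{{\mathcal M}}
\def\E{{\mathcal E}}
\def\K{{\mathcal K}}
\def\D{{\mathcal D}}
\def\A{{\mathcal A}}
\def\LL{{\mathcal L}}
\def\HH{{\mathcal H}}
\def\ee{{\mathfrak e}}
\def\hh{{\mathsf h}}
\def\tp{\tilde\varphi}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Soliton resolution for the dispersive $b$-family]{A rigidity result for fast fronts of the dispersive $b$-family of equations with application to soliton resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Holm--Staley $b$-family on a constant background $\kappa>0$. This equation is dispersive, and it is not integrable unless $b\in\{2,3\}$. For every $b>1$ we prove that each solution with a positive momentum density in $\kappa+H^1(\R)$ converges, in the region $x>K\kappa t$, to a finite sum of smooth solitary waves. The constant $K$ depends only on $b$, and no smallness, extra decay or genericity is assumed. When the dispersion is weak compared with the data, these waves carry almost all of the mass. The proof rests on the rigidity of the shape of a fast front and on a convexity property of the equation in Lagrangian coordinates.
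\end{abstract}
\maketitle

\section{Introduction}
The Holm--Staley $b$-family of equations is
\begin{equation}\label{bf}
u_t-u_{txx}+(b+1)uu_x=bu_xu_{xx}+uu_{xxx},\qquad (t,x)\in\R^2 .
\end{equation}
In terms of the momentum density $y=u-u_{xx}$ it becomes $y_t+uy_x+bu_xy=0$. Its only integrable members are the Camassa--Holm equation ($b=2$, \cite{CH}) and the Degasperis--Procesi equation ($b=3$, \cite{DP}). Nevertheless, the simulations in \cite{HS} suggest that a general hump breaks up into an ordered train of solitary waves for every $b>1$. This is an instance of the soliton resolution conjecture. Without integrability, the conjecture is known mainly for symmetric solutions of wave equations, whose solitons do not travel (see \cite{DKM,JL}).

When $u$ vanishes at infinity, \eqref{bf} has no linear dispersion and its solitary waves are the peakons $ce^{-|x-ct|}$. Resolution into peakons was obtained for $b=2$ by Eckhardt and Teschl \cite{ET} through spectral theory. Molinet \cite{M1,M2} showed, without using integrability, that a solution with nonnegative momentum which stays exponentially localized while moving to the right is a peakon. He deduced the asymptotic stability of peakons for $b=2,3$. Their orbital stability for all $b>1$, for nonnegative momentum, is a recent result of Chen and Qiao \cite{CQ}.

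We consider the dispersive case, in which $u\to\kappa>0$ at infinity. Writing $u=\kappa+\hat u(t,x-\kappa t)$ adds the term $b\kappa\hat u_x$ to the left side of \eqref{bf}, as in the shallow water models. Solutions now emit radiation, which travels at speeds up to $(b+1)\kappa$. For each $c>(b+1)\kappa$ there is a unique smooth solitary wave $\kappa+Q_c(x-ct)$ with $Q_c$ even and decaying. These waves are orbitally stable for all $b>1$, by Lafortune--Pelinovsky \cite{LP} and Long--Liu \cite{LL}. For $b=2$, a Liouville theorem near a soliton and asymptotic stability are proved in \cite{CLLW}. The long time behavior of general decaying data has been found by Riemann--Hilbert methods for $b=2$ \cite{BKST} and $b=3$ \cite{BS,ZWF}. For $\kappa>0$ and $b\notin\{2,3\}$ we know of no result showing that solitary waves emerge from general data.

We work in the class
$$
Y_\kappa=\{u\in\kappa+H^3(\R)\ :\ u-u_{xx}>0\},
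$$
in which \eqref{bf} is globally well posed. With $m=y/\kappa$, the following nonnegative quantities are conserved:
\begin{align*}
\M(u)&=\kappa\int_\R\bigl(m-bm^{1/b}+b-1\bigr)\,dx,\\
\E(u)&=\kappa\int_\R\Bigl(\bigl(m^{\frac1{2b}}-m^{-\frac1{2b}}\bigr)^2+4\bigl(\partial_xm^{-\frac1{2b}}\bigr)^2\Bigr)dx .
\end{align*}
We call $\M$ the mass. Our main result is the following.

\begin{theorem}\label{main}
For every $b>1$ there is $K=K(b)>b+1$ with the following property. Let $\kappa>0$, $u_0\in Y_\kappa$, and let $u$ be the solution of \eqref{bf} with initial value $u_0$. There are an integer $J\ge0$, speeds $c_1\ge\dots\ge c_J\ge K\kappa$ and $C^1$-functions $x_j$, with $\dot x_j\to c_j$ and $x_j-x_{j+1}\to+\infty$, such that
\begin{equation}\label{res}
\lim_{t\to+\infty}\Bigl\|u(t)-\kappa-\sum_{j=1}^JQ_{c_j}(\cdot-x_j(t))\Bigr\|_{H^3(]K\kappa t,+\infty[)}=0 .
\end{equation}
\end{theorem}

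The next theorem measures how much of the solution these waves account for.

\begin{theorem}\label{mass}
In Theorem \ref{main}, with $C$ depending only on $b$,
$$
\M(u_0)-C\,\E(u_0)\le\sum_{j=1}^J\M(\kappa+Q_{c_j})\le\M(u_0).
$$
\end{theorem}

\begin{remark}
Fix any hump $y_0\ge0$ with $\sqrt{y_0}\in H^1(\R)$, and take the initial momentum $\kappa+y_0$. The density of $\M$ is $y_0-b\kappa(m^{1/b}-1)\in[0,y_0]$. That of $\E$ is at most $\kappa(m^{1/b}-1)+4m^{-1}(\partial_x\sqrt{y_0})^2$. By dominated convergence, $\M\to\int y_0$ and $\E\to0$ as $\kappa\to0$. So for weak dispersion, or equivalently for a tall hump, the solitary waves in \eqref{res} carry all but an arbitrarily small fraction of the mass.
\end{remark}

We also obtain a dispersive counterpart of the rigidity theorem of \cite{M2}. It requires no closeness to a solitary wave.

\begin{definition}
A solution $u\in C(\R;Y_\kappa)$ is almost localized along $x(\cdot)$ if for every $\varepsilon>0$ there is $R$ such that $\|y(t)-\kappa\|_{H^1(|x-x(t)|>R)}\le\varepsilon$ for all $t\ge0$.
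\end{definition}

\begin{theorem}\label{liou}
Let $b>1$, and let $u\not\equiv\kappa$ be almost localized along $x(\cdot)$, with $\liminf_{t\to+\infty}x(t)/t>K\kappa$. Then $u=\kappa+Q_c(x-x_0-ct)$ for some $c$ and $x_0$.
\end{theorem}

\begin{remark}
One expects Theorem \ref{main} to hold for every $K>b+1$. We do not prove this. Our constant $K$ is large, and we describe neither the slower waves nor the radiation.
\end{remark}

We extract the waves one at a time, starting from the right. Three facts are used.
\begin{enumerate}
\item If what remains of the solution has a fast front, then at some times this front looks like the leading flank of a large solitary wave.
\item This shape is rigid. From then on, the front stays close to a solitary wave of varying amplitude, up to a point behind the crest, whatever collides with it from behind.
\item The amplitude is almost nondecreasing. In Lagrangian coordinates, \eqref{bf} is a conservation law whose nonlocal flux is convex. The unknown and possibly huge part of the solution behind the wave therefore enters a relative entropy identity with a favorable sign.
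\end{enumerate}

Several tools are borrowed. The Lagrangian coordinate is the reciprocal transformation of \cite{DHH}, and the use of $u\pm u_x$ is classical \cite{C}. Weighted monotonicity and exponential weights come from Martel--Merle \cite{MM} and Pego--Weinstein \cite{PW}. Splitting off a small solution to dispense with decay assumptions follows Mizumachi \cite{Mi}. For relative entropy see \cite{Da}. When $\kappa=0$, the flow of momentum to the right is exploited in \cite{M1,M2,CQ}, and the third fact replaces this sign property.

Section \ref{s2} introduces the Lagrangian equation and its solitary waves. Section \ref{s3} contains the first two facts and Section \ref{s4} the third. The theorems are proved in Section \ref{s5}. Three technical lemmas are proved in the appendix.

\section{Global well-posedness and solitary waves}\label{s2}
By the scaling $u\mapsto\lambda u(\lambda t,x)$ we may take $\kappa=2$. Then $m=y/2$ and $u=e^{-|\cdot|}*m$. We set
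$$
\gamma=b-1,\qquad a=\tfrac14\min(\gamma,1).
$$
The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $b$.

Since $(m^{1/b})_t+(um^{1/b})_x=0$, the characteristics $x(t,X)$ can be labelled so that $x_t=u(t,x)$ and $x_X=m^{-1/b}(t,x)$. Our unknown is
$$
\varphi(t,X)=\tfrac1b\log m(t,x(t,X)),\qquad v=e^{-\varphi}=x_X .
$$
Splitting the convolution at $x$ gives $u=A+B$ and $u_x=B-A$, where
\begin{equation}\label{AB}
\begin{aligned}
A[\varphi](X)&=\int_{-\infty}^Xe^{-\int_{X'}^Xv}\,v^{-\gamma}(X')\,dX',\\
B[\varphi](X)&=\int_X^{\infty}e^{-\int^{X'}_Xv}\,v^{-\gamma}(X')\,dX'.
\end{aligned}
\end{equation}
Note that $B(X)$ is an average of $m=v^{-b}$ over $[X,+\infty[$. Equation \eqref{bf} becomes
\begin{equation}\label{lag}
\varphi_t=F(\varphi):=A-B,\qquad A_X=v^{-\gamma}-vA,\qquad B_X=vB-v^{-\gamma}.
\end{equation}
In particular $v_t=u_X$ and $\partial_XF(\varphi)=2v^{-\gamma}-v(A+B)$. We write
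$$
G(\varphi,\psi)=F(\varphi+\psi)-F(\varphi)-F(\psi),\qquad \|\psi\|_{Z}=\|e^{-|\cdot-Z|/2}\psi\|_{L^2}.
$$

\begin{lemma}\label{inter}
If $\|\varphi\|_{H^1},\|\psi\|_{H^1}\le R$, then
\begin{equation}\label{lip}
|A[\varphi]-A[\psi]|+|B[\varphi]-B[\psi]|\le C_R\,e^{-0.9|\cdot|}*|\varphi-\psi|,
\end{equation}
and $G=G(\varphi,\psi)$ satisfies
\begin{multline}\label{bil}
(|G|+|G_X|)(X)\\ \le C_R\int_\R e^{-0.9|X-X'|}\sup_{[X,X']}|\varphi|\ \Bigl(|\psi(X)|+|\psi(X')|+\int_{[X,X']}|\psi|\Bigr)dX' .
\end{multline}
If moreover $|\varphi|\le Re^{-0.9|X-Z|}$, then
\begin{equation}\label{bil2}
|G|+|G_X|\le C_R\bigl(e^{-0.3|X-Z|}\|\psi\|_Z+e^{-0.8|X-Z|}|\psi|\bigr).
\end{equation}
\end{lemma}

The densities of $\M/2$ and $\E/2$ with respect to $dX$ are
$$
\Lambda(v)=v^{-\gamma}+\gamma v-b,\qquad \Gamma(\varphi)=(1-v)^2+\varphi_X^2 .
$$

\begin{proposition}
Every $\varphi_0\in H^1(\R)$ generates a unique solution $\varphi\in C^1(\R;H^1)$ of \eqref{lag}. It is bounded in $H^1$ and satisfies
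\begin{gather}
\Lambda_t+\gamma\bigl((A-1)(B-1)\bigr)_X=0,\label{law1}\\
\Gamma_t+\bigl(2(u-2)(1-v)-\tfrac4\gamma\Lambda\bigr)_X=0 .\label{law2}
\end{gather}
\end{proposition}

\begin{proof}
We have $F(0)=0$, and $F$ is Lipschitz on bounded sets of $H^1$ by \eqref{lip} and the formula for $\partial_XF$. The two laws follow directly from \eqref{lag}. The conserved quantity $\int\Gamma$ bounds $\int|1-e^{-\varphi}||\varphi_X|$, hence $\|\varphi\|_{L^\infty}$, hence $\|\varphi\|_{H^1}$.
\end{proof}

The function
$$
H(v)=\frac{4\Lambda(v)}{\gamma(1-v)^2}=4b\int_0^1(1-\theta)(1-\theta+\theta v)^{-b-1}d\theta
$$
decreases from $+\infty$ to $2b$ on $]0,1]$. So for $\sigma>2b$ there is an even positive function $\Phi=\Phi_\sigma(\xi)$, strictly decreasing to $0$ on $\R_+$, such that
\begin{equation}\label{prof}
\Phi'^2=(1-V)^2\bigl(1-H(V)/\sigma\bigr),\qquad V=e^{-\Phi}.
\end{equation}
We associate with it
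\begin{gather*}
M=V^{-b},\qquad \varpi=(M-1)V,\qquad \alpha=\tfrac\sigma2(1-V-\Phi'),\qquad\beta=\tfrac\sigma2(1-V+\Phi'),\\
\bar A=1+\alpha,\qquad\bar B=1+\beta,\qquad \bar w=\int_\xi^\infty(1-V),\qquad\bar I=\tfrac12(\bar w-\Phi)=\frac1\sigma\int_\xi^\infty\beta .
\end{gather*}
Differentiating \eqref{prof} gives $\alpha'=\varpi-V\alpha$ and $\beta'=V\beta-\varpi$. Hence $A[\Phi]=\bar A$, $B[\Phi]=\bar B$ and $F(\Phi)=-\sigma\Phi'$. The solution $\Phi_\sigma(X-\sigma t)$ is the solitary wave of speed $c=\sigma+2$. We put $E(\sigma)=\int\Lambda(V)$. Clearly
$$
0\le\alpha,\beta\le\sigma(1-V),\qquad|\Phi'|\le1-V,\qquad\Lambda(V)\le\varpi\asymp V^{-\gamma}(1-V).
$$

\begin{lemma}\label{sol}
There are $L_0\ge1$ and $\eta\in\,]0,a/\gamma]$ such that the following holds for large $\sigma$.
\begin{enumerate}
\item[(i)] As $\sigma\to\infty$, $V^{-\gamma}/\sigma\to\frac\gamma4\sech^2(\gamma\xi/2)$ and $\sigma\partial_\sigma\Phi\to1/\gamma$ locally uniformly. Moreover $E(\sigma)/\sigma\to1$ and $E'(\sigma)\to1$.
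\item[(ii)] $|\Phi'|\ge0.9(1-V)$ for $|\xi|\ge L_0$, and $\alpha\asymp\varpi$ for $\xi\le-L_0$. On $\R$, $\varpi\lesssim\sigma e^{-3a|\xi|}$ and $\beta\lesssim\sigma e^{-3a\xi}$.
\item[(iii)] $\sigma|\partial_\sigma M|\lesssim(M-1)(1+|\xi|/\sigma)$.
\item[(iv)] For every $L$, $\sigma|\partial_\sigma\bar I|\le C_L\sigma^{-\eta}e^{-a\xi}$ for $\xi\ge-L$.
\item[(v)] Locally uniformly in $\sigma$, $\Phi=O(e^{-0.9|\xi|})$, $e^{-|\xi|}=O(\varpi)$, and $|\partial_\sigma\Phi|+|\partial_\sigma\Phi'|=O(e^{-0.8|\xi|})$.
\end{enumerate}
\end{lemma}

\section{A rigidity result for fast fronts}\label{s3}
We use the parameters
$$
\varepsilon_0,\quad\varepsilon,\quad L,\quad\nu,\quad\ell,\quad\sigma_*,\quad D,\quad K_0 ,
$$
chosen in this order. The numbers $\varepsilon_0,\varepsilon,\nu$ are small and the others are large, each in terms of $b$ and the preceding ones. \emph{None of them depends on the solution.} Constants $C_L$, $C_D$ depend on $b$ and the indicated parameter.

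Fix a solution $\varphi$. For $k\ge1$ we say that $(H_k)$ holds if there are $C^1$-functions $X_j,\sigma_j$, $1\le j<k$, defined for large $t$, with the following properties. First,
$$
\dot X_j=\sigma_j\ge\sigma_*,\qquad\sigma_j\to\sigma_j^\infty<\infty,\qquad X_i-X_j\to+\infty\quad(i<j).
$$
Second, with $\Phi_j=\Phi_{\sigma_j}(\cdot-X_j)$ and $\psi_j=\varphi-\sum_{i<j}\Phi_i$,
\begin{gather}
\int^{\infty}\bigl(\|\psi_{j+1}\|_{X_j}^2+\dot\sigma_j^2\bigr)dt<\infty\quad\text{for }j<k,\label{H1}\\
\|\psi_k\|_{H^1(X>X_{k-1}-R)}\to0\quad\text{for every }R .\label{H2}
\end{gather}
The property $(H_1)$ is empty. The heart of the paper is the following step.

\begin{proposition}\label{step}
If $(H_k)$ holds, then either $\|\psi_k(t)\|_{H^1(X>(K_0+1)t)}\to0$ or $(H_{k+1})$ holds.
\end{proposition}

We assume $(H_k)$ until the end of Subsection \ref{s51}. Note that
\begin{equation}\label{count}
E_*:=\sum_{j<k}E(\sigma_j^\infty)\le\int\Lambda(v),
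\end{equation}
so $k$ and the $\sigma_j^\infty$ are bounded in terms of the solution. We denote by $C_*$ constants which may depend on the solution and on all the above parameters. We shall finally choose a small $\delta_0$, and then large times $t_0$ and $t_1$. The constants $C_*$ do not depend on these last three choices.

\subsection{Removing the radiation ahead of the front}
\begin{lemma}\label{small}
For every small $\delta_0>0$ there are $t_0$, $X^\sharp$ and $\rho\in C^1([t_0,+\infty[;H^1)$ such that $\tp=\psi_k-\rho$ satisfies
\begin{equation}\label{tp}
\tp_t=F(\tp+\rho)-F(\rho)=F(\tp)+g,\qquad g=G(\tp,\rho),
\end{equation}
and $\tp(t_0,X)=0$ for $X\ge X^\sharp$. Moreover
$$
\|\rho(t)\|_{H^1}\le\delta_0,\qquad\|\rho(t)\|_{H^1(X>\sigma_*t/2)}\to0,\qquad\int\|e^{-|\cdot-Z(t)|/8}\rho(t)\|_{H^1}^2dt\le\delta_0^2
$$
for every $C^1$-curve $Z$ with $\dot Z\ge\sigma_*$, defined on any subinterval of $[t_0,+\infty[$.
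\end{lemma}

Quantities built from $\tp$ carry a tilde. We have $\|\tp\|_{H^1}\le C_*$. By \eqref{lip} and Gronwall's lemma, $e^{X/2}\tp$ is bounded, locally uniformly in time. We may therefore define
$$
w=\int_X^\infty(1-\tilde v),\qquad I=\tfrac12(w-\tp),\qquad g_1=\int_X^\infty\tilde vg .
$$
They satisfy
\begin{equation}\label{wI}
w_t=\tilde u-2+g_1,\qquad I_t=\tilde B-1+\tfrac12(g_1-g),\qquad\bigl(e^{X+w}\bigr)_X=e^{X+2I}.
\end{equation}
The point of these variables is that $\tilde A$, which carries the influence of everything on the left, is absent from the equation for $I$.

\subsection{Formation of a front}
Define the position of the front by
$$
Y(t)=\frac1a\log\sup_X\ e^{aX}\min(|\tp(t,X)|,1).
$$
Then $|\tp|\le e^{-a(X-Y)}$ for $X\ge Y$, and $|\tp|\le C_*e^{-a(X-Y)}$ on $\R$. For small $\delta_0$, \eqref{bil} gives
\begin{equation}\label{gY}
|g|+|g_1|\le e^{-a(X-Y)}\quad\text{on }\R .
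\end{equation}

Suppose that $Y(t)-K_0t$ is bounded above. By \eqref{tp} and \eqref{lip}, $|\tp_{tX}|\le C_*e^{-a(X-Y)}$. Integrating in time, $|\tp|+|\tp_X|=O(e^{-a(X-K_0t)})$ for $X\ge X^\sharp$. Together with Lemma \ref{small}, this gives the first alternative of Proposition \ref{step}. From now on we assume that $Y(t)-K_0t$ is unbounded above.

\begin{lemma}\label{seed}
There are arbitrarily large times $t_1$, and points $X_0$, such that
$$
w(t_1,X_0)\ge D-C,\qquad |I(t_1,X)|\le\frac{C_D}{K_0}e^{-a(X-X_0)}\quad\text{for }X\ge X_0 .
$$
\end{lemma}

\begin{proof}
There are arbitrarily large $t_1$ such that, with $Y_1=Y(t_1)$,
\begin{equation}\label{record}
Y(t)\le Y_1-K_0(t_1-t)\quad\text{on }[t_0,t_1],\qquad X_0:=Y_1-D>X^\sharp .
\end{equation}
On $[X_0,+\infty[$ we have $I(t_0)=0$. We claim that, as long as $|I|\le1$ there and $t\le t_1$,
$$
|\tilde B-1|\le C_De^{-a(X-Y(t))}\quad\text{for }X\ge X_0 .
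$$
For $X\ge Y(t)$ this holds because $\tilde B$ is an average of $e^{b\tp}$ over $[X,+\infty[$. For $X_0\le X\le Y(t)$, the function $X+w$ is increasing, so $w(X)\le D+w(Y(t))\le D+C$. Hence $\tp=w-2I\le D+C$ and $0\le\tilde B\le C_D$, which proves the claim. We integrate the equation for $I$, using \eqref{gY} and \eqref{record}. This gives the stated bound on $I$ at all these times, and closes the continuity argument for large $K_0$.

At time $t_1$, the last identity in \eqref{wI} now gives, for $X\ge X_0$,
$$
e^{w}=1+ze^{-(X-Y_1)}+O\Bigl(\frac{C_D}{K_0}e^{-a(X-X_0)}\Bigr),\qquad z=e^{-D}\bigl(e^{w(X_0)}-1\bigr)\ge-e^{-D}.
$$
If $|z|$ were below a small constant $c$, we would have $|\tp|\le\frac12e^{-a(X-Y_1)}$ for $X\ge Y_1-1$. This contradicts the definition of $Y_1$. Since $e^{-D}<c$, we get $z\ge c$.
\end{proof}

\subsection{Rigidity of the shape of the front}
By Lemma \ref{sol}(i) and (iv),
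\begin{equation}\label{dw}
\frac1{2\gamma}\le\sigma\partial_\sigma\bar w_\sigma(\xi)\le\frac2\gamma\qquad\text{for }\sigma\ge\sigma_*/2,\quad-L\le\xi\le\ell .
\end{equation}
We can therefore define $X_k(t)$ and $\sigma(t)=\sigma_k(t)$ for $t\ge t_1$ by
\begin{equation}\label{mod}
X_k(t_1)=X_0-\ell,\qquad\dot X_k=\sigma,\qquad w(t,X_-)=\bar w_\sigma(X_--X_k),
\end{equation}
where
$$
X_-=\max(X_0,X_k-L).
$$
Indeed, the last condition in \eqref{mod} determines $\sigma$ as a locally Lipschitz function of $(t,X_k)$. By Lemma \ref{seed}, $\sigma(t_1)\ge c_\ell e^{\gamma D}$ with $c_\ell>0$ depending only on $b,\ell$. Let $[t_1,t^*[$ be the maximal interval on which these functions are defined with $\sigma>\sigma_*$.

From now on $\xi=X-X_k(t)$, and the profiles $\Phi,V,\bar I,\dots$ are evaluated at $(\sigma(t),\xi)$. With a large constant $C_0=C_0(b)$, put
$$
\omega(\xi)=\exp\bigl(-a\xi+C_0e^{-3a\xi}\bigr),\qquad N(t)=\sup_{X\ge X_-}\frac{|I-\bar I|}{\omega},\qquad r(t)=\|e^{-|\xi|/8}\rho\|_{H^1}.
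$$
For $\xi\ge-L$ we have $e^{-a\xi}\le\omega\le C_Le^{-a\xi}$. The function $N$ is continuous, and $\dot N$ denotes its upper right derivative.

\begin{proposition}\label{rigid}
On $[t_1,t^*[$ we have $N\le\nu$, $\sigma\le C_*$, and for $X\ge X_-$,
\begin{gather}
\sigma|\tp-\Phi|+|\tilde B-\bar B|\le C_L\sigma Ne^{-a\xi},\label{close}\\
|g|+|g_1|\le C_*(r+\delta_0N)e^{-a\xi}.\label{gg}
\end{gather}
Moreover
\begin{gather}
\dot\sigma\,\partial_\sigma\bar w=\tilde u-\bar A-\bar B+\dot X_-(\tilde v-V)+g_1\quad\text{at }X=X_-,\label{sig}\\
\dot N\le-\tfrac a4\sigma N+C_L\sigma^{-1-\eta}|\dot\sigma|+C_*r .\label{Nd}
\end{gather}
Finally, there is $t_2<t^*$ with $X_k(t_2)-L=X_0$ and $\sigma(t_2)\ge2\sigma_*$.
\end{proposition}

\begin{proof}
Since $\bar I\lesssim e^{-3a\xi}$, Lemma \ref{seed} gives
$$
N(t_1)\le C_De^{a\ell}/K_0+Ce^{-2a\ell}\le\nu/4 .
$$
We argue on an interval where $N\le\nu$, and take $X\ge X_-$.

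By \eqref{mod} and the last identity in \eqref{wI}, which also holds for $(\bar w,\bar I)$,
$$
e^{w-\bar w}-1=e^{-X-\bar w}\int_{X_-}^Xe^{X'}\bigl(e^{2I}-e^{2\bar I}\bigr)dX' .
$$
Here $\bar I\le C_L$ and $e^{-\bar w}\le V\le V^a\lesssim\sigma^{-a/\gamma}e^{a|\xi|}$. Therefore
\begin{equation}\label{ww}
|w-\bar w|\le C_LNVe^{-a\xi}\le C_LN\min\bigl(\sigma^{-a/\gamma},e^{-a\xi}\bigr).
\end{equation}
This gives the bound on $\tp-\Phi$ in \eqref{close}. In particular $\Phi\le C_*$ at $X_-$, so $\sigma\le C_*$. On all of $\R$ we now have $|\tp|\le C_*(e^{-\xi/2}+Ne^{-a\xi})$ and $|\rho|\lesssim\min(\delta_0,re^{|\xi|/8})$. Then \eqref{bil} yields \eqref{gg}.

The integrand of $\tilde B(X)$ in \eqref{AB} is that of $\bar B(X)$ multiplied by
$$
\exp\bigl((w-\bar w)(X)+(\gamma-1)(w-\bar w)(X')-2\gamma(I-\bar I)(X')\bigr).
$$
We have $X'\ge X$, the weight $\omega$ is decreasing, and $\bar B\le1+C\sigma e^{-3a\xi}$. With \eqref{ww} we get
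\begin{equation}\label{BB}
|\tilde B-\bar B|\le\bigl(C\sigma e^{-3a\xi}+C_L\sigma^{1-\eta}\bigr)N\omega ,
\end{equation}
where $C$ does not depend on $C_0$ or $L$. This completes \eqref{close}.

At a fixed label $X$,
\begin{gather*}
\partial_t(I-\bar I)=\tilde B-\bar B-\dot\sigma\partial_\sigma\bar I+\tfrac12(g_1-g),\\
\partial_t\omega=\sigma\bigl(a+3aC_0e^{-3a\xi}\bigr)\omega .
\end{gather*}
Choose $3aC_0$ larger than the constant $C$ in \eqref{BB}. The growth of $\omega$ then absorbs the first term of \eqref{BB}. The second term and the term $C_*\delta_0N$ are absorbed because $\sigma_*$ is large and $\delta_0$ is small. Since $X_-$ is nondecreasing, we obtain \eqref{Nd} from Lemma \ref{sol}(iv).

Differentiating \eqref{mod} gives \eqref{sig}. There $\tilde u\ge0$, $\bar A+\bar B\le\sigma+2$, $0\le\dot X_-\le\sigma$ and $|g_1|\le1$. So \eqref{dw} gives the one-sided bound
\begin{equation}\label{one}
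\dot\sigma\ge-C\sigma^2 .
\end{equation}
It follows that $\sigma^{-1-\eta}|\dot\sigma|\le-\eta^{-1}\frac d{dt}\sigma^{-\eta}+C\sigma^{1-\eta}$. Hence, for a suitable $C_L'$, the function $N_1=N+C_L'\sigma^{-\eta}$ satisfies
$$
\dot N_1\le-\tfrac a4\sigma\bigl(N_1-C_L\sigma_*^{-\eta}-C_*\delta_0\bigr).
$$
Thus $N_1\le\nu/2$, which closes the continuity argument.

Finally, by \eqref{one}, $\sigma\ge c_\ell e^{\gamma D}e^{-C(\ell+L)}\ge2\sigma_*$ as long as $\int_{t_1}^t\sigma\le\ell+L$.
\end{proof}

\section{Almost monotonicity of the amplitude}\label{s4}
We now take $t\in[t_2,t^*[$, so that $X_-=X_k-L$, and compare the full solution $\varphi$ with $\Phi$.

By \eqref{close}, $\psi_{j+1}\ge\psi_k\ge1$ on $[X_-,X_-+1]$ for all $j<k$. By \eqref{H2}, $X_j-X_k$ is therefore as large as we wish if $t_1$ is large, and tends to $+\infty$ if $t^*=\infty$. Also $e^{-(X_j-X_k)}\le C_*\|\psi_{j+1}\|_{X_j}^2$. Put
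$$
\ee(t)=C_*\Bigl(r+\sum_{j<k}e^{-(X_j-X_k)/2}\Bigr),\qquad n(t)=\sigma N+\ee .
$$
We take the constant so large that $\ee$ dominates the last term of \eqref{Nd} and that, by \eqref{lip} and \eqref{gg},
\begin{equation}\label{true}
\sigma|\varphi-\tp|+|A-\tilde A|+|B-\tilde B|\le\ee,\qquad|g_1|\le\ee+N\qquad\text{for }|\xi|\le L .
\end{equation}
By Lemma \ref{small} and \eqref{H1}, for small $\delta_0$ and large $t_1$,
\begin{equation}\label{err}
\ee\le1,\qquad n\le2\nu\sigma,\qquad\int_{t_2}^{t^*}\ee^2dt\le1 .
\end{equation}

\subsection{A relative entropy identity}
Write $\delta v=v-V$, $\delta A=A-\bar A$, $\delta B=B-\bar B$, and
\begin{gather*}
d=\Lambda(v)-\Lambda(V)-\Lambda'(V)\delta v=v^{-\gamma}-V^{-\gamma}+\gamma M\delta v,\\
q_A=d-\delta v\,\delta A,\qquad q_B=d-\delta v\,\delta B,\qquad W_A=\bar B-M,\qquad W_B=M-\bar A .
\end{gather*}
Let $h(s)=s-1-\log s$ and $\hh=h(v/V)$. Then $d\ge\gamma V^{-\gamma}\hh\ge\gamma\varpi\hh$. From \eqref{lag},
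\begin{equation}\label{lin}
\begin{aligned}
\delta A_X+V\delta A+(\bar A+\gamma M)\delta v&=q_A,&\qquad-W_A'+VW_A&=M',\\
-\delta B_X+V\delta B+(\bar B+\gamma M)\delta v&=q_B,&W_B'+VW_B&=M' .
\end{aligned}
\end{equation}

\begin{lemma}\label{ident}
We have
$$
d_t+\gamma(\delta A\,\delta B)_X=-\gamma(W_Aq_A+W_Bq_B)+\gamma\dot\sigma\,\partial_\sigma M\,\delta v .
$$
\end{lemma}

\begin{proof}
Let $\delta u=\delta A+\delta B$. Using \eqref{law1}, $v_t=u_X$ and $\Lambda'(V)=\gamma(1-M)$, we find
\begin{multline*}
d_t+\gamma\bigl((A-1)(B-1)-\alpha\beta-(M-1)\delta u\bigr)_X\\
=-\gamma M'(\delta u+\sigma\delta v)+\gamma\dot\sigma\partial_\sigma M\delta v .
\end{multline*}
Next, $W_A(\bar A+\gamma M)+W_B(\bar B+\gamma M)=bM(\bar B-\bar A)=\sigma M'$. So \eqref{lin} gives
$$
M'(\delta u+\sigma\delta v)=W_Aq_A+W_Bq_B-(W_A\delta A-W_B\delta B)_X .
$$
When the fluxes are collected, their linear terms cancel and $\delta A\,\delta B$ remains.
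\end{proof}

\subsection{The Lyapunov functional}
Let $t_3\in[t_2,t^*[$ be a time with $\sigma_3:=\sigma(t_3)\ge2\sigma_*$, and let $X_l=X_-(t_3)$. This is a fixed label, and a subscript $l$ denotes evaluation at $X_l$. Let $\chi(\xi)$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $\xi\le0$ and to $0$ for $\xi\ge1$. For $t\ge t_3$ put
$$
\LL=\int_{X_l}^\infty\bigl(\Lambda(v)-\chi d\bigr),\qquad\Theta_+=\int_{X_l}^{X_-}(M-1)v,\qquad\K=\int_{X_l}^{X_-}\varpi\hh .
$$

\begin{proposition}\label{lyap}
There is $C_1=C_1(b,L)$ such that, on any interval starting at $t_3$ on which
\begin{equation}\label{boot}
|\sigma-\sigma_3|\le\varepsilon\sigma_3,\qquad\gamma\Theta_+\le2\varepsilon\sigma_3,
\end{equation}
the function $\HH=\LL-C_1\sigma_3N^2$ satisfies, in the integrated sense,
\begin{equation}\label{Hd}
\dot\HH\ge c(\sigma\K+\sigma^2N^2)-C_L\ee^2-C\sigma\varpi_l .
\end{equation}
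\end{proposition}

\begin{proof}
By \eqref{law1} and Lemma \ref{ident}, with integrals over $X\ge X_l$,
\begin{equation}\label{Ld}
\begin{aligned}
\frac{\dot\LL}\gamma={}&\bigl[(A-1)(B-1)-\delta A\delta B\bigr]_l+\int\chi(W_Aq_A+W_Bq_B)\\
&-\int\chi'\Bigl(\delta A\delta B-\frac\sigma\gamma d\Bigr)-\dot\sigma\int\chi\,\partial_\sigma M\,\delta v .
\end{aligned}
\end{equation}
By \eqref{close} and \eqref{true},
\begin{equation}\label{core}
(M-1)|\delta v|+|\delta B|\le C_Ln,\qquad\sigma d\le C_Ln^2\qquad\text{for }|\xi|\le L .
\end{equation}

\emph{Step 1: the linear terms.} We claim that
\begin{equation}\label{Th}
\Theta:=\int_{X_l}^{X_k+1}\Bigl(1+\frac{|\xi|}\sigma\Bigr)(M-1)|\delta v|\le C\varepsilon\sigma,\qquad\Theta^2\le C\varepsilon\sigma\K+C_Ln^2 .
\end{equation}
Given $X\in[X_l,X_-(t)]$, let $t'\in[t_3,t]$ be such that $X_-(t')=X$. As $u>0$, we have $x(t,X)\ge x(t',X)$. By \eqref{sig} and \eqref{true},
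$$
\frac d{dt}x(t,X_-)=(u+\sigma v)(X_-)\le\sigma+C+\frac d{dt}\bar w_\sigma(-L).
$$
By \eqref{dw} and \eqref{boot}, $\bar w_\sigma(-L)$ varies by at most $C$. Integrating from $t'$ to $t$ gives $\int_X^{X_-}v\le C|\xi|$. Consider
$$
\mu=\int_{X_l}^{X_-}(1+|\xi|/\sigma)^2(M-1)(v+V).
$$
Since $M-1\lesssim\sigma^{1+1/\gamma}e^{-3a|\xi|}$, the region $|\xi|\ge\sigma$ contributes at most $1$. So $\mu\le4\Theta_++C\sigma e^{-3aL}+1\le C\varepsilon\sigma$. Because $(s-1)^2\lesssim(1+s)h(s)$, the part of $\Theta$ with $\xi\le-L$ is at most $\min(\mu,C\sqrt{\mu\K})$. The remaining part is at most $C_Ln$. This proves \eqref{Th}.

\emph{Step 2: convexity behind the wave.} Define $\xi_c<-L$ by $M(\xi_c)=\varepsilon_0\sigma$, and let $X_c=\max(X_l,X_k+\xi_c)$. We show that there is a number $\A\ge0$ such that
\begin{equation}\label{Ac}
|\delta A(X_c)|\lesssim\A+\Theta+\varpi_l
\end{equation}
and
\begin{multline}\label{left}
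\bigl[(A-1)(B-1)-\delta A\delta B\bigr]_l+\int_{X_l}^{X_c}(W_Aq_A+W_Bq_B)\\
\ge c\sigma\Bigl(\A+\int_{X_l}^{X_c}\varpi\hh\Bigr)-C\sigma\varpi_l-\varepsilon_0\sigma\bigl(\bar B\,h(B/\bar B)\bigr)(X_c).
\end{multline}
For $\xi\le-L$, Lemma \ref{sol} gives $\bar A\lesssim V^{-\gamma}$ and $\beta\bar A+\alpha\bar B\lesssim\sigma\varpi$. So the boundary term is
\begin{equation}\label{bd}
[\beta\delta A+\alpha\delta B+\alpha\beta]_l\ge\beta_lA_l-C\sigma\varpi_l .
\end{equation}
At $X_c$ we have $V\le1/4$ and $\beta\asymp\sigma$. If $X_c=X_l$, both claims thus hold with $\A=A_l$.

Assume that $X_c>X_l$, and put $\Pi(X',X)=\exp(-\int_{X'}^XV)$. On $[X_l,X_c]$, $M$ is increasing, so $0\le W_B\le\varepsilon_0\sigma$. Also $M-1\le bM(1-V)$ and $\beta\ge\frac\sigma2(1-V)$, so $\beta/2\le W_A\le\beta$. From $\beta'\le V\beta$ we get
\begin{equation}\label{Pi}
\Pi(X',X)\,\beta(X)\le\beta(X')\qquad\text{for }X'\le X.
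\end{equation}
Let $A^\sharp(X)=\bar A_l\,\Pi(X_l,X)$ and
$$
R_A(X)=\delta A+A^\sharp+\int_{X_l}^X\Pi(X',X)\bigl((\bar A-A^\sharp+\gamma M)\delta v\bigr)(X')\,dX' .
$$
Then $R_A'+VR_A=q_A-A^\sharp\delta v$ and $R_A(X_l)=A_l$. The inequality $e^s\ge1+s$ gives
$$
e^{-\int_{X'}^Xv}v^{-\gamma}(X')\ge\Pi(X',X)V^{-\gamma}(X')\Bigl(1-\int_{X'}^X\delta v-\gamma\frac{\delta v}V(X')+\gamma\hh(X')\Bigr).
$$
We integrate over $X'\in[X_l,X]$ and discard the positive contribution of $X'<X_l$ to $A$. Since $\int_{X_l}^X\Pi V^{-\gamma}dX'=\bar A-A^\sharp$, Fubini's theorem yields
$$
R_A\ge R^\flat:=\gamma\int_{X_l}^X\Pi(X',X)(V^{-\gamma}\hh)(X')\,dX'\ge0 .
$$
Set $\A=R_A(X_c)$. By \eqref{Pi}, $\Pi(X',X_c)\lesssim1-V(X')$. As $\bar A\le M$ and $M(1-V)\le M-1$, this gives \eqref{Ac}.

Integrating by parts with \eqref{lin}, we have on $[X_l,X_c]$
\begin{gather*}
\int W_Aq_A=W_A(X_c)\A-(W_AA)_l+\int M'R_A+\int W_AA^\sharp\delta v,\\
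(W_AR^\flat)(X_c)+\int M'R^\flat=\gamma\int W_AV^{-\gamma}\hh .
\end{gather*}
Moreover $\delta v\ge-V\sqrt{2\hh}$, so
$$
\int W_AA^\sharp\delta v\ge-\frac\gamma4\int W_AV^{-\gamma}\hh-C\int W_A(A^\sharp)^2V^{\gamma+2}.
$$
By \eqref{Pi}, $W_AA^\sharp\le\beta_l\bar A_l\lesssim\sigma\varpi_l$. Also $A^\sharp V^\gamma\lesssim\Pi(X_l,\cdot)$ and $\int V\Pi(X_l,\cdot)\le1$. So the last integral is $O(\sigma\varpi_l)$. Since $W_AV^{-\gamma}\asymp\sigma\varpi$, we conclude that
\begin{equation}\label{Apart}
\int_{X_l}^{X_c}W_Aq_A\ge c\sigma\Bigl(\A+\int_{X_l}^{X_c}\varpi\hh\Bigr)-\beta_lA_l-C\sigma\varpi_l .
\end{equation}

For the other term, let $B^\flat$ solve
$$
-B^\flat_X+VB^\flat+(\bar B+\gamma M)\delta v=0,\qquad B^\flat(X_c)=\bigl(\bar B\log(B/\bar B)\bigr)(X_c),
$$
and put $R_B=\delta B-B^\flat$. Apply $e^s\ge1+s$ as above to both terms of
$$
B(X)=B(X_c)e^{-\int_X^{X_c}v}+\int_X^{X_c}e^{-\int_X^{X'}v}v^{-\gamma}(X')\,dX' .
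$$
This gives $B\ge\bar B+B^\flat$, that is $R_B\ge0$. As $-R_B'+VR_B=q_B$,
$$
\int_{X_l}^{X_c}W_Bq_B=-\bigl[W_BR_B\bigr]_{X_l}^{X_c}+\int_{X_l}^{X_c}M'R_B\ge-\varepsilon_0\sigma\bigl(\bar B\,h(B/\bar B)\bigr)(X_c).
$$
Together with \eqref{bd} and \eqref{Apart}, this proves \eqref{left}.

\emph{Step 3: the interval $[X_c,X_k+1]$.} Put
$$
\D=\int_{X_c}^{X_k+1}d,\qquad S=\A+\D+\varpi_l+\Theta+C_Ln .
$$
On this interval $M\ge\varepsilon_0\sigma$, so $|W_A|+|W_B|+\bar A+\bar B+M\le C(M-1)$. Here and below $C$ may depend on $\varepsilon_0$, which depends only on $b$. We rewrite \eqref{lin} as
$$
\delta A_X+v\delta A=d-(\bar A+\gamma M)\delta v,\qquad-\delta B_X+v\delta B=d-(\bar B+\gamma M)\delta v .
$$
Integrate the first equation from $X_c$ and the second from $X_k+1$. With \eqref{Ac} and \eqref{core} we get
\begin{equation}\label{mid}
|\delta A|\le CS,\qquad-C\Theta-C_Ln\le\delta B\le\D+C\Theta+C_Ln .
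\end{equation}
In particular $B\ge\bar B/2$ at $X_c$, so $\bar Bh(B/\bar B)\lesssim\min(|\delta B|,\delta B^2/\sigma)$ there, with an absolute constant. For small $\varepsilon_0$, the last term of \eqref{left} is therefore at least $-\sigma\D/4-C\Theta^2-C_Ln^2$.

On $[X_c,X_-]$ we have $W_A+W_B=\sigma\Phi'\ge\sigma/2$. By \eqref{core} and \eqref{mid},
$$
\int_{X_c}^{X_k+1}\chi(W_Aq_A+W_Bq_B)\ge\frac\sigma2\D-C_Ln^2-C\Theta S .
$$
The term with $\chi'$ in \eqref{Ld} is bounded by $C_LnS$. By \eqref{sig}, \eqref{true} and \eqref{mid},
\begin{equation}\label{sS}
|\dot\sigma|\le C\sigma S .
\end{equation}
By Lemma \ref{sol}(iii), the last term of \eqref{Ld} is then bounded by $C\Theta S$. Since $d\ge\gamma\varpi\hh$, we have shown that
$$
\dot\LL\ge c\sigma(\A+\D+\K)-C\sigma\varpi_l-(C\Theta+C_Ln)S .
$$
By \eqref{Th} and \eqref{err},
$$
(C\Theta+C_Ln)S\le(C\varepsilon+C_L\nu)\sigma(\A+\D+\K+\varpi_l)+C_Ln^2 .
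$$
Our choice of $\varepsilon$ and $\nu$ now gives
\begin{equation}\label{Lfin}
\dot\LL\ge c\sigma(\A+\D+\K)-C\sigma\varpi_l-C_L(\sigma^2N^2+\ee^2).
\end{equation}

\emph{Step 4: conclusion.} By \eqref{Nd}, \eqref{sS} and \eqref{Th},
\begin{align*}
\sigma_3\frac d{dt}N^2&\le-\frac a4\sigma^2N^2+C_L\sigma^{1-\eta}NS+C\ee^2\\
&\le-\frac a8\sigma^2N^2+C_L\sigma^{1-\eta}(\A+\D+\K+\varpi_l)+C_L\ee^2 .
\end{align*}
We multiply by a large $C_1$ and subtract from \eqref{Lfin}. Since $\sigma_*$ is chosen after $L$, this gives \eqref{Hd}.
\end{proof}

\subsection{The wave persists for all time}
\begin{proposition}\label{pers}
We have $t^*=+\infty$, and $t_3$ can be chosen so that \eqref{boot} holds on $[t_3,+\infty[$. For this choice, $\HH$ has a limit at $+\infty$ and $\int^\infty(\K+N^2)\,dt<\infty$.
\end{proposition}

\begin{proof}
On $[X_l,X_-]$ the integrand of $\LL$ is $\Lambda(V)-\gamma(M-1)\delta v$. Its integral is $-\gamma\Theta_++O(\sigma e^{-3aL})$. On $[X_-,+\infty[$ we have $\varphi=\tp+\rho+\sum_{j<k}\Phi_j$, and $|\tp|\le C_*e^{-a\xi}$. So for small $\delta_0$ and large $t_1$,
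$$
\Bigl|\int_{X_-}^\infty\bigl(\Lambda(v)-\Lambda(\tilde v)\bigr)-E_*\Bigr|\le1 .
$$
By \eqref{close},
$$
\int_{X_-}^\infty\Lambda(\tilde v)=E(\sigma)+O(\sigma e^{-3aL}+C_L\nu\sigma).
$$
Recall that $E(\sigma)/\sigma\to1$, and use \eqref{core} for $\chi d$. Under \eqref{boot} we obtain
$$
|\HH-E_*-\sigma+\gamma\Theta_+|\le\varepsilon\sigma_3/10 .
$$
Since $\dot X_k=\sigma$, we have $\int\sigma\varpi_l\,dt\lesssim\sigma_3e^{-3aL}$. Then \eqref{Hd} and \eqref{err} give $\HH(t)\ge\HH(t_3)-\varepsilon\sigma_3/10$. As $\Theta_+(t_3)=0$, it follows that
$$
\sigma-\gamma\Theta_+\ge(1-\varepsilon/2)\sigma_3 .
$$
Hence $\sigma\ge(1-\varepsilon/2)\sigma_3>\sigma_*$ and $\gamma\Theta_+\le\frac32\varepsilon\sigma_3$. So \eqref{boot} can only cease to hold when $\sigma$ reaches $(1+\varepsilon)\sigma_3$.

We start with $t_3=t_2$. Whenever $\sigma$ reaches $(1+\varepsilon)\sigma_3$, we take that time as the new $t_3$. Since $\sigma\le C_*$, this happens finitely many times. On the last interval, $\HH\le\int\Lambda(v)$ and the negative terms in \eqref{Hd} are integrable. The remaining claims follow.
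\end{proof}

\section{Resolution into solitary waves}\label{s5}
\subsection{End of the proof of Proposition \ref{step}}\label{s51}
We verify $(H_{k+1})$. We already know that $\sigma\ge\sigma_*$ and that $X_j-X_k\to+\infty$ for $j<k$. Put $\zeta=\tp-\Phi$, so that
$$
\psi_{k+1}=\zeta+\rho=\varphi-\Phi-\sum_{j<k}\Phi_j .
$$
We use the first expression for $X\ge X_-$ and the second for $X\le X_-$. By Lemma \ref{sol}(v),
$$
\|\psi_{k+1}\|_{X_k}^2\le C_*\bigl(\K+N^2+\ee^2+e^{-(X_k-X_l)}\bigr).
$$
By \eqref{sig} and \eqref{lip}, $|\dot\sigma|\le C_*(\|\psi_{k+1}\|_{X_k}+N+\ee)$. Proposition \ref{pers} now gives \eqref{H1} for $j=k$.

The function $\|\psi_{k+1}\|^2_{X_k}$ is integrable and Lipschitz, so it tends to $0$. Lemma \ref{small} gives $r\to0$, and thus $\ee\to0$. By \eqref{Nd} and $\dot\sigma\in L^2$, also $N\to0$. Hence $\dot\sigma\to0$. As $\zeta$ is bounded in $H^1$, it tends to $0$ locally uniformly in $\xi$. With \eqref{close} we get $\sup_\R e^{a\xi}|\zeta|\to0$. Next,
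$$
\zeta_t=F(\tp+\rho)-F(\Phi+\rho)+G(\Phi,\rho)-\dot\sigma\partial_\sigma\Phi .
$$
By Lemma \ref{inter}, $|\zeta_{tX}|\le\theta(t)e^{-a\xi}$ on $\R$, for some nonincreasing function $\theta$ tending to $0$. For $t\ge t'$ this gives $|\zeta_X(t)|\le|\zeta_X(t')|+C\theta(t')e^{-a\xi}$. We let $t\to\infty$ and then $t'\to\infty$, and obtain $\|\zeta\|_{H^1(\xi>-R)}\to0$ for every $R$. By Lemma \ref{small}, the same holds for $\psi_{k+1}$. This is \eqref{H2} for $k+1$.

It follows that $\HH-E(\sigma)\to E_*$. Indeed, the region $\xi<-R$ contributes at most $C_*e^{-R/2}$ to $\LL$. So $E(\sigma)$ converges. Since $E'\ge1/2$ on $[\sigma_*,+\infty[$, $\sigma$ converges as well. \qed

\subsection{Proof of Theorem \ref{main}}
By \eqref{count}, the second alternative of Proposition \ref{step} occurs only finitely many times. So for some $k$, $(H_k)$ holds and
\begin{equation}\label{resL}
\Bigl\|\varphi-\sum_{j<k}\Phi_{\sigma_j^\infty}(\cdot-X_j)\Bigr\|_{H^1(X>(K_0+1)t)}\to0 .
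\end{equation}
The order of the $X_j$ forces $\sigma_1^\infty\ge\sigma_2^\infty\ge\cdots$. Put $c_j=\sigma_j^\infty+2$ and $x_j(t)=x(t,X_j(t))$. By \eqref{H2} and \eqref{lip},
$$
\dot x_j=(u+\sigma_jv)(X_j)\to c_j .
$$
Since $v$ is bounded above and below, $x_j-x_{j+1}\to+\infty$, and the $H^1$-norms in $x$ and in $X$ are equivalent.

Take $K_1>K_0+1$ larger than all the $\sigma_j^\infty$. By \eqref{resL}, $u-2$ tends to $0$ at the label $K_1t$ as $t\to\infty$, uniformly over times in $[0,t]$. On intervals of length $O(t)$ we have $\int|v-1|=O(\sqrt t)$. Therefore $x(t,K_1t)=(K_1+2)t+o(t)$, and then
$$
x(t,(K_0+1)t)=(K_0+3)t+o(t).
$$
Near $X_j$, the map $\xi\mapsto x(t,X_j+\xi)-x_j$ converges in $C^1_{loc}$ to the corresponding map of the solitary wave. So \eqref{H2} and \eqref{resL} show that $y-2-\sum_j(Q_{c_j}-Q_{c_j}'')(\cdot-x_j)$, which is bounded in $H^1(\R)$, tends to $0$ in $H^1(x>(K_0+4)t)$. Applying $(1-\partial_x^2)^{-1}$ gives \eqref{res} with $K=(K_0+5)/2$. The waves with $c_j<2K$ tend to $0$ in the region $x>2Kt$, and we discard them. \qed

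\subsection{Proof of Theorem \ref{mass}}
The upper bound follows from \eqref{count}. For the lower bound we return to the variable $x$. Let $p=m^{1/b}$ and $\lambda=m-bp+\gamma\ge0$. By \eqref{law1},
$$
\lambda_t+\mathfrak j_x=0,\qquad\mathfrak j=u\lambda+\gamma(A-1)(B-1).
$$
For $i\in\mathbb Z$, let $\lambda_i$, $\pi_i$, $\Gamma_i$ be the integrals over $[i,i+1]$ of $\lambda$, of $|p-1|$, and of the density of $\E$. A hat denotes convolution with $e^{-|i|}$. Since $m-1=\lambda+b(p-1)$, we have on $[i,i+1]$
$$
u\ge\lambda_i/e-2\gamma,\qquad(A-1)(B-1)\ge-C\hat\pi_i(\hat\lambda_i+\hat\pi_i).
$$
Separating the sets $p\le2$ and $p>2$ gives $\pi_i\lesssim\lambda_i^{1/2}+\min(\lambda_i,\lambda_i^{1/b})$. As $b>1$, $\pi_i^2\le\tau\lambda_i^2+C_\tau\lambda_i$ for every $\tau>0$.

Let $s=2K+3$, and let $\theta>0$ be a bounded weight with $|\theta'|\le\theta/2$. The above convolution is bounded on $\ell^2(\theta)$, so
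$$
\int\theta(\mathfrak j-s\lambda)\,dx\ge\sum_i\theta(i)(c\lambda_i^2-C\lambda_i).
$$
Only indices with $\lambda_i\le C/c$ contribute negatively, and for these $\lambda_i\lesssim\Gamma_i$. This is clear if $\Gamma_i$ exceeds a small constant. Otherwise $p^{-1/2}-1$ is small in $H^1(]i,i+1[)$, and then $\lambda\lesssim(p^{-1/2}-1)^2$ there. Hence
$$
\int\theta(\mathfrak j-s\lambda)\,dx\ge-C\|\theta\|_{L^\infty}\E(u_0).
$$

Take $\theta_T=T^{-1}\mathbf 1_{[-2T,-T]}*\frac14e^{-|\cdot|/2}$ and $\Psi_T(x)=\int_{-\infty}^x\theta_T$. We apply the last inequality to $\theta_T(\cdot-st)$ and integrate over $[0,T]$:
$$
\int\Psi_T(x-sT)\lambda(T,x)\,dx\ge\int\Psi_T(x)\lambda(0,x)\,dx-C\E(u_0).
$$
As $T\to\infty$, the integral on the right tends to $\M(u_0)/2$. The weight on the left tends to $0$ uniformly for $x\le2KT$. By \eqref{res}, the left side is thus at most $\frac12\sum_j\M(2+Q_{c_j})+o(1)$. \qed

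\subsection{Proof of Theorem \ref{liou}}
By almost localization, $\|u(t)-\kappa\|_{H^3(x<K\kappa t)}\to0$, and each wave in \eqref{res} stays at a bounded distance from $x(t)$. So $J\le1$ and the convergence \eqref{res} holds in $H^3(\R)$. Since $\M(u)>0$, we have $J=1$.

We now use the orbital stability theorem of \cite{LP} and \cite[Theorem 1.1]{LL}. For $b>1$, $c>(b+1)\kappa$ and $\varepsilon>0$, it gives $\delta>0$ such that a solution in $Y_\kappa$ which is $\delta$-close in $H^3$ to $\kappa+Q_c$ at one time is $\varepsilon$-close to a translate of $\kappa+Q_c$ at every $t\in\R$. We apply it from arbitrarily large times. Then $u(0)$ is arbitrarily close to the translates of $\kappa+Q_{c_1}$, so it is one of them. \qed

\section{Appendix}
\subsection{Proof of Lemma \ref{inter}}
On bounded sets of $H^1$ we have $\int_{[X,X']}v\ge|X-X'|-C_R|X-X'|^{1/2}$. So the integrand $\exp\bigl(\gamma\varphi(X')-\int_{[X,X']}e^{-\varphi}\bigr)$ in \eqref{AB} is at most $C_Re^{-0.95|X-X'|}$. Its first derivative in a direction $f_1$ is bounded by
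$$
C_Re^{-0.95|X-X'|}\Bigl(|f_1(X')|+\int_{[X,X']}|f_1|\Bigr).
$$
Its second derivative in the directions $f_1,f_2$ is bounded by the same quantity times $(1+|X-X'|)\sup_{[X,X']}|f_2|$. This gives \eqref{lip}. It also gives \eqref{bil} for
$$
G=\int_0^1\!\!\int_0^1F''(s\varphi+s'\psi)[\varphi,\psi]\,ds\,ds' .
$$
For $G_X$ we apply Leibniz's rule to $\partial_XF=2v^{-\gamma}-v(A+B)$.

For \eqref{bil2}, let $\varrho=|X-X'|+\operatorname{dist}(Z,[X,X'])$. The first two factors in \eqref{bil} are together at most $Re^{-0.9\varrho}$. Every point of $[X,X']$ lies within $\varrho$ of $Z$. So inserting the weight of $\|\cdot\|_Z$ costs $e^{\varrho/2}$, and $e^{-0.4\varrho}\le e^{-0.3|X-Z|}e^{-0.1|X-X'|}$. The Cauchy--Schwarz inequality then gives the first term of \eqref{bil2}. For the term with $|\psi(X)|$ we use $e^{-0.9\varrho}\le e^{-0.8|X-Z|}e^{-0.1|X-X'|}$. \qed

\subsection{Proof of Lemma \ref{sol}}
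The function $\Phi^\flat=\Phi-\gamma^{-1}\log\sigma$ solves
$$
(\Phi^\flat)''=V(1-V)+2V/\sigma-2e^{\gamma\Phi^\flat},\qquad V=\sigma^{-1/\gamma}e^{-\Phi^\flat},\qquad(\Phi^\flat)'(0)=0 .
$$
Its value at $0$ is determined by $\frac\gamma4(1-V)^2=e^{\gamma\Phi^\flat}+(\gamma V-b)/\sigma$. It is thus a smooth function of $(\sigma^{-1/\gamma},\sigma^{-1})$ near $(0,0)$. This gives the first limit in (i).

The function $\vartheta=\sigma\partial_\sigma\Phi-1/\gamma$ satisfies $|\vartheta''|\lesssim|\vartheta|+V$, $\vartheta'(0)=0$ and $|\vartheta(0)|\lesssim\sigma^{-\eta_0}$, where $\eta_0=\min(1,1/\gamma)$. Since $V\lesssim\sigma^{-1/\gamma}e^{|\xi|}$, Gronwall's lemma gives
\begin{equation}\label{gr}
V+|\vartheta|+|\vartheta'|\lesssim\sigma^{-\eta_0}e^{C|\xi|}.
\end{equation}
This proves the second limit in (i).

Since $H(V)\asymp V^{-\gamma}$, there is $L_0$ such that $H(V)/\sigma\le0.19$ for $|\xi|\ge L_0$ and large $\sigma$. There $|\Phi'|\ge0.9(1-V)$. For $\xi\ge L_0$, the logarithmic derivative of $V^{-1}-1$ is then at most $-0.9$. That of $V^{-\gamma}-1\asymp\varpi$ is at most $-0.9\gamma(1-V)/(1-V^\gamma)\le-3a$. That of $1-V$ is at least $-1$. By \eqref{prof}, $\alpha\beta=\sigma\Lambda(V)/\gamma$. For $\xi\le0$ we have $\beta\asymp\sigma(1-V)$, so $\alpha\asymp\varpi$. Also $\beta(\xi)=\alpha(-\xi)$. This proves (ii) and the first two claims of (v).

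Differentiating \eqref{prof} in $\sigma$ gives, for $\xi\ge L_0$,
$$
\Bigl(\frac{\sigma\partial_\sigma\Phi}{\Phi'}\Bigr)'=\frac{2\Lambda(V)}{\gamma\sigma\Phi'^2}\lesssim\frac{V^{-\gamma}}\sigma\lesssim\frac1\sigma+e^{-3a\xi}.
$$
Together with \eqref{gr}, this shows that
\begin{equation}\label{ds}
\sigma|\partial_\sigma\Phi|\lesssim(1-V)(1+|\xi|/\sigma)\quad\text{on }\R,
\end{equation}
and it gives the rest of (v). Since $M(1-V)\le M-1$, (iii) follows. The limits of $E(\sigma)/\sigma$ and of $E'(\sigma)=\gamma\int\varpi\,\partial_\sigma\Phi$ follow by dominated convergence, because $\int\frac\gamma4\sech^2(\gamma\xi/2)\,d\xi=1$.

Finally let $z=\beta/\sigma=(1-V+\Phi')/2$. By \eqref{gr}, $\sigma|\partial_\sigma z|\lesssim\sigma^{-\eta_0}e^{C|\xi|}$. For $\xi\ge L_0$,
$$
z=\tfrac12(1-V)\bigl(1-\sqrt{1-H(V)/\sigma}\bigr),\qquad|VH'(V)|\le(b+1)H(V).
$$
So \eqref{ds} gives $\sigma|\partial_\sigma z|\lesssim z(1+\xi/\sigma)\lesssim e^{-2a\xi}$ there. Interpolating between the two bounds, $\sigma|\partial_\sigma z|\le C_L\sigma^{-\eta}e^{-a\xi}$ on $\xi\ge-L$ for a small $\eta=\eta(b)$. Integration gives (iv). \qed

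\subsection{Proof of Lemma \ref{small}}
Since $\partial_t\Phi_j=F(\Phi_j)+\dot\sigma_j\partial_\sigma\Phi_j$, we have
$$
\partial_t\psi_k=F(\psi_k)+\sum_{j<k}f_j,\qquad f_j=G(\Phi_j,\psi_{j+1})-\dot\sigma_j\partial_\sigma\Phi_j .
$$
By \eqref{bil2}, Lemma \ref{sol}(v) and \eqref{H1}, the functions $\mathfrak f_j=\|e^{|\cdot-X_j|/4}f_j\|_{H^1}$ are square integrable at $+\infty$. Let $\rho$ solve
$$
\rho_t=F(\rho)+\sum_{j<k}f_j,\qquad\rho(t_0)=\chi_+\psi_k(t_0),
$$
where $\chi_+$ is a smooth cutoff equal to $0$ for $X\le X^\sharp-1$ and to $1$ for $X\ge X^\sharp$. Then \eqref{tp} holds. By taking $t_0$ and then $X^\sharp$ large, we make
$$
\delta_1^2=\|\rho(t_0)\|_{H^1}^2+\sum_j\int_{t_0}^\infty\mathfrak f_j^2\,dt
$$
as small as we wish.

Let $\Psi'=\sech(\cdot/4)$, $\Psi(-\infty)=0$, and $r_Z=\|e^{-|\cdot-Z|/8}\rho\|_{H^1}$. Suppose that $\|\rho\|_{H^1}\le1$. By \eqref{lip}, the integral of $\Psi'(\cdot-Z)$ against the flux in \eqref{law2} is at most $Cr_Z^2$. Since $\sigma_*$ is large, every curve with $\dot Z\ge\sigma_*/4$ satisfies
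\begin{equation}\label{mono}
\frac d{dt}\int\Psi(\cdot-Z)\Gamma(\rho)+r_Z^2\le C\sum_j\mathfrak f_jr_{X_j}.
\end{equation}
The same right side bounds $\frac d{dt}\int\Gamma(\rho)$. We add this bound to \eqref{mono} for $Z=X_1,\dots,X_{k-1}$, and obtain
$$
\sup_t\|\rho\|_{H^1}^2+\sum_j\int r_{X_j}^2dt\le C_*\delta_1^2 .
$$
So $\rho$ is global and small, and the right side of \eqref{mono} has integral at most $C_*\delta_1^2$. This gives the bound along any curve $Z$.

Finally, we integrate \eqref{mono} over $[t',T]$ with $Z(t)=\sigma_*(t+T)/4$. Letting $T\to\infty$ and then $t'\to\infty$ gives $\|\rho(T)\|_{H^1(X>\sigma_*T/2)}\to0$. \qed

\end{document}
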